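\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\wt}{\mathrm{wt}\,}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bx}{\boxtimes}
\newcommand{\wk}{\circledast}

\title{\bf $C_{1}$-cofiniteness and ribbon tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a simple self-contragredient vertex operator algebra of CFT type with finitely many strong generators. We prove that the $C_1$-cofinite $V$-modules and their contragredients generate an abelian ribbon tensor category of $V$-modules. Its structure is given by convergent products of intertwining operators, and it contains Huang's category as a full braided tensor subcategory. We do not assume semisimplicity, $C_2$-cofiniteness, or that contragredients are $C_1$-cofinite. The main step is a convergence theorem for correlation functions with arbitrarily many insertions from contragredient modules.
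\end{abstract}

\section{Introduction}

In a chiral conformal field theory, every sector should have a conjugate sector. For a vertex operator algebra $V$, this means that the tensor categories of Huang, Lepowsky and Zhang \cite{HLZ} should be rigid, with contragredients as duals. Rigidity is the source of quantum dimensions, link invariants and exactness of fusion.

Nahm \cite{N} singled out $C_1$-cofiniteness as the finiteness condition adapted to fusion. Huang \cite{H1} derived differential equations from it, and Miyamoto \cite{Mi} showed that it is preserved by fusion. After the constructions in \cite{CJORY} and \cite{CY}, which need additional hypotheses, Huang proved the following general result.

\begin{thm}[\cite{H3}]\label{huang}
The category $\cC$ of $C_1$-cofinite grading-restricted generalized $V$-modules is a vertex tensor category, and hence a braided tensor category with a twist.
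\end{thm}

This theorem provides neither kernels nor duals; see also \cite{MN}. Rigidity was proved by Kazhdan and Lusztig \cite{KL} for affine Lie algebras at suitable levels and by Huang \cite{H2} for strongly rational vertex operator algebras. Etingof and Penneys \cite{EP} discovered that in semisimple braided categories it can be deduced from a bound on the growth of endomorphism algebras. Recently McRae \cite{Mc} obtained a nonsemisimple theorem of this kind, and with it rigidity for simple self-contragredient $\N$-graded $C_2$-cofinite vertex operator algebras. His theorem concerns r-categories, so to apply it to $\cC$ one must know that $\cC$ is closed under contragredients. This is the hypothesis that Theorem \ref{huang} was designed to avoid.

Without it there is an analytic obstacle. The differential equations in \cite{H3} allow at most two modules that are not $C_1$-cofinite. A theory with conjugate sectors needs correlation functions containing any number of contragredients. We construct these functions and obtain our main theorem:

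\begin{thm}\label{main}
Let $V$ be a simple self-contragredient vertex operator algebra of CFT type with finitely many strong generators. There is a full subcategory $\cO$ of the category of grading-restricted generalized $V$-modules, and for $W_1,W_2\in\cO$ an object $W_1\wk W_2\in\cO$ with a surjective intertwining operator $\Y$ of type $\binom{W_1\wk W_2}{W_1\;W_2}$, with the following properties.
\begin{enumerate}
\item $\cO$ contains $\cC$ and is closed under finite direct sums, submodules, quotients and contragredients. Its objects have finite length.
\item All products and iterates of the operators $\Y$ are convergent expansions of multivalued analytic functions with regular singularities. They satisfy associativity and commutativity, and make $(\cO,\wk,V)$ a braided tensor category.
\item $\cO$ is rigid, the dual of $W$ is $W'$, and $e^{2\pi iL(0)}$ is a ribbon twist.
\item On $\cC$ this structure is that of Theorem \ref{huang}. Every object of $\cO$ is a subquotient of $A\wk B'$ for some $A,B\in\cC$.
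\end{enumerate}
\end{thm}

The product $\wk$ is canonical. It is the space of intermediate states in the crossed channel of the four-point function whose direct channel is $V$. This is analogous to Wassermann's four-point formula for Connes fusion \cite{W}. By Theorem \ref{main}, every $C_1$-cofinite module has a quantum dimension and defines invariants of framed links. If $\cC$ is closed under contragredients, then $\cO=\cC$ and we recover rigidity in the setting of \cite{Mc}.

Two things are not proved here. We do not decide whether $\cO=\cC$ always holds. Also, when a factor lies outside $\cC$, we do not claim that $\Y$ is universal among all intertwining operators.

The proof starts from the growth argument of \cite{EP} and \cite{Mc}, which yields a linear relation among braidings. This relation shows that a formal dual becomes $C_1$-cofinite after fusion with a suitable auxiliary field, much as conjugates are built from finite statistics in \cite{DHR}. We then multiply a formal correlation function by solutions of a Riemann--Hilbert problem, in the spirit of generalized rationality \cite{H0}. The result is a Laurent polynomial in the position of the auxiliary field. It is therefore determined by finitely many terms of its expansion at a contragredient insertion. These terms contain one contragredient fewer, and convergence follows by induction.

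Section 2 contains the facts about correlation functions that we need, and the growth estimate. In Section 3 we construct traces on $\cC$ and adjoin formal duals. The convergence theorem is proved in Section 4, and Theorem \ref{main} in Section 5.

\section{Correlation functions and a growth estimate}

Throughout, $V$ is as in Theorem \ref{main}. We fix a finite set $G$ of homogeneous strong generators of positive weight that contains the conformal vector. A {\it module} is a generalized $V$-module with finite-dimensional weight spaces and weights in finitely many sets $h+\N$. Objects of $\cC$ are modules by \cite[Proposition 3.1]{H3}. Intertwining operators may contain logarithms. We write $\bx$, $\Y$, $\sigma$ and $\theta=e^{2\pi iL(0)}$ for the tensor product, the canonical intertwining operators, the braiding and the twist of $\cC$. Associators are suppressed.

By the symmetries of intertwining operators (\cite{FHL}, \cite[II]{HLZ}) and $V\cong V'$, the vertex operator of a module $W$ gives an intertwining operator $E=E_W$ of type $\binom{V}{W'\,W}$. It satisfies $E(f'y,z)w=E(y,z)fw$ for module maps $f$. Up to $\theta^{\pm1}$, the operator $E_{W'}$ is obtained from $E_W$ by skew-symmetry. Since $V$ is simple, we have:
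\begin{equation}\label{span}
\parbox{0.8\textwidth}{If submodules $N\subset W'$ and $M\subset W$ pair nontrivially, then the coefficients of $E(y,z)w$ for $y\in N$, $w\in M$ span $V$.}
\end{equation}

A multivalued analytic function on a configuration space is of {\it Nilsson class} if its branches have moderate growth and span a finite-dimensional space. Equivalently, it solves a flat algebraic connection with regular singularities \cite{D}. In the usual normal crossing compactification, boundary divisors correspond to clusters of points and corners to bracketings. At a corner, a Nilsson class function is a finite sum of powers and logarithms times convergent power series. Its coefficients along a divisor are again of Nilsson class.

The expansions at two corners that differ by one rebracketing or one half turn are related by continuing each coefficient in one variable. So if a composite of intertwining operators is the expansion of a Nilsson class function, then applying an associativity or commutativity relation to two adjacent operators gives another expansion of that function. Equalities between composites are meant in this sense. Continuation is along the real line unless a half turn is indicated. A counterclockwise half turn takes $\Y(b,z_2)\Y(a,z_1)$ to $(\sigma\bx1)\Y(a,z_1)\Y(b,z_2)$.

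A {\it correlator} with inputs $W_1,\dots,W_n$ and output $W_0$ is a multilinear map from $W_0'\times W_1\times\dots\times W_n$ to Nilsson class functions of $z_1,\dots,z_n$ that satisfies the $L(-1)$-derivative property and the Jacobi identity. Thus elements of $V$ can be inserted at additional points. The result is rational in those points, and its expansions at the $z_i$ and at $\infty$ are given by the module structures. If $(z_1-z_2)^{\alpha}\log^k(z_1-z_2)$ occurs in the expansion at $z_1=z_2$, we call $\alpha+\wt w_1+\wt w_2$ an {\it intermediate weight}.

\begin{lem}\label{ope}
Suppose that the intermediate weights of a correlator $F$ at $z_1=z_2$ lie in finitely many sets $h+\N$, independently of the vectors. Then
$$F=\bar F(\Y_F(w_1,z_1-z_2)w_2,\dots),$$
where $\Y_F$ is a surjective intertwining operator into a lower-bounded generalized module $M$, and $\bar F$ is a correlator that vanishes identically on no nonzero vector of $M$.
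\end{lem}
\begin{proof}
Let $M$ be the span of the coefficients, regarded as functions of $z_2$ and of the remaining points and vectors. It is graded by intermediate weight. Insert $v\in V$ at $\zeta$ and expand at $z_1=z_2$. Each coefficient is rational in $\zeta$, and is determined by the corresponding $m\in M$ through its expansion at $\infty$. Define $v_km$ as its residue against $(\zeta-z_2)^k$ at $z_2$. Deforming the contour to circles around $z_1$ and $z_2$ shows that $v_km\in M$ and gives the Jacobi identity for $\Y_F$. The same argument with two insertions gives the Jacobi identity for $M$.
\end{proof}

For homogeneous $v$, put $v(k)=v_{\mathrm{wt}\,v-1+k}$. We call this mode {\it raising} if $k<0$ and {\it lowering} if $k>0$. Let $T(W)$ be the quotient of $W$ by the images of all raising modes. The zero modes act on $T(W)$.

We use two standard consequences of the commutator and iterate formulas. First, $C_1(W)$ is spanned by the $v_{-k}w$ with $v\in G$ and $k\ge1$. Second, if the weights of $W$ lie in finitely many sets $h+\N$, then $W$ is spanned by ordered monomials in the raising modes of $G$, applied to homogeneous lifts of a basis of $T(W)$. (Use induction on the weight of the lift, and then on the sum of the weights of the generators in the monomial.) In particular, such a $W$ is a finitely generated module if and only if $\dim T(W)<\infty$.

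\begin{prop}\label{twoleg}
Let $N_0$ and $N_1$ be modules.
\begin{enumerate}
\item A product of intertwining operators from $N_0$ to $N_1$, with inserted vectors in objects of $\cC$ and with modules as intermediate spaces, is a correlator.
\item A correlator with inputs $A,B\in\cC$ and $N_0$ and with output $N_1$ factors through $A\bx B$ when the first two points collide.
\item If in addition $N_0$ and $N_1'$ are finitely generated, then Lemma \ref{ope} applies to the inputs $B$ and $N_0$ of this correlator.
\end{enumerate}
\end{prop}
\begin{proof}
Part 1 is \cite[Theorem 3.3]{H3}, which gives differential equations with regular singularities for such products.

Part 2 is proved as in \cite{H3}; we recall the steps, which do not require $N_0,N_1\in\cC$. For fixed vectors of $N_0$ and $N_1'$, the reduction in \cite[Theorem 3.2]{H3} bounds the intermediate weights from below, uniformly on $A\otimes B$. By the proof of \cite[VII, Theorem 11.4]{HLZ}, the homogeneous terms of the expansion generate lower-bounded modules in $(A\otimes B)^*$. By \cite[Theorem 4.4]{H3}, every such module lies in $(A\bx B)'$. Now apply Lemma \ref{ope}.

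For Part 3, place $a,b,n_0,n'$ at $1,t,0,\infty$ and multiply the correlator by $t^{\mathrm{wt}\,b+\mathrm{wt}\,n_0}$. For $v\in G$ of weight $\Delta$ and $k\ge1$, apply the Jacobi identity with the functions
\begin{equation}\label{test}
\zeta^{\Delta-1-k},\qquad\zeta^{\Delta-1+k},\qquad\zeta^{\Delta-1}(\zeta-1)^{-k},\qquad t^k\zeta^{\Delta-1}(\zeta-t)^{-k}.
\end{equation}
The first two remove a raising mode from $n_0$ or $n'$ and decrease $\Re(\wt n_0+\wt n')$. The last two remove $v_{-k}$ from $a$ or $b$. They decrease $\Re(\wt a+\wt b)$ without increasing the previous sum. With our normalization, all coefficients lie in $\C[t,(1-t)^{-1}]$. So finitely many of the normalized functions generate all the others over this ring, which is regular at $t=0$.
\end{proof}

\begin{lem}\label{fg}
Let $A\in\cC$ and let $N$ be a finitely generated module. Let $\Y_0$ be a surjective intertwining operator of type $\binom{P}{A\,N}$, where $P$ is a generalized module with weights in finitely many sets $h+\N$. Then $P$ is a finitely generated module.
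\end{lem}
\begin{proof}
Project the series $z^{\mathrm{wt}\,a+\mathrm{wt}\,n}\Y_0(a,z)n$ to $T(P)$. The first and last functions in \eqref{test}, with $t=z$, show that the projected series span a finite-dimensional vector space. This space is stable under $z\,d/dz$, so each of its elements has finitely many nonzero coefficients. Hence $\dim T(P)<\infty$.
\end{proof}

The next result verifies the moderate growth condition of \cite{EP} and \cite{Mc}. Its proof uses the relations that define the Frenkel--Zhu bimodule \cite{FZ}.

\begin{prop}\label{growth}
For $X\in\cC$, there is $C$ such that $\dim\End(X^{\bx n})\le C^n$ for all $n$.
\end{prop}
\begin{proof}
For a finite-dimensional space $T$ on which the zero modes act, let $s(T)$ be the infimum of all $s\ge1$ for which some norm on $T$ satisfies $\|v(0)\|\le s^{\mathrm{wt}\,v}$ for every $v\in G$. If $T$ has an invariant filtration, then $s(T)$ is the maximum of $s$ over the factors, as one sees by rescaling complements. We claim that
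\begin{equation}\label{step}
s(T(X\bx N))\le s(T(N))+C_0\qquad(N\in\cC),
\end{equation}
with $C_0$ depending only on $X$.

Filter $N$ by the submodules generated by its successive weight spaces. Since $\bx$ and $T$ are right exact, we may assume that $N$ is generated by a weight space $S\cong T(N)$ killed by all lowering modes. Let $\pi(x\otimes n)$ be the image of $\Y(x,1)n$ in $T(X\bx N)$. Then $\pi$ is surjective on $X\otimes S$. For $v\in G$ of weight $\Delta$, $n\in S$ and $k\ge2$, the Jacobi identity gives
\begin{align*}
\sum_{j\ge0}\tbinom{\Delta}{j}\pi(v_{j-k}x\otimes n)&=0,\\
\sum_{j\ge0}\tbinom{\Delta-1}{j}\pi(v_{j-1}x\otimes n)&=\pi(x\otimes v(0)n),\\
\sum_{j\ge0}\tbinom{\Delta-1}{j}\pi(v_{j}x\otimes n)&=v(0)\pi(x\otimes n)-\pi(x\otimes v(0)n).
\end{align*}
Let $x_1,\dots,x_d$ be homogeneous vectors spanning $X$ modulo $C_1(X)$, and put $h_i=\Re\,\wt x_i$. Reducing the third identity by the first two gives
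$$v(0)\pi(x_i\otimes n)=\pi(x_i\otimes v(0)n)+\sum_l\pi(x_l\otimes p_{vil}\,n).$$
Here $p_{vil}$ is a noncommutative polynomial in the zero modes of $G$, independent of $N$, of total weight at most $\Delta-1+h_i-h_l$. Take a norm on $S$ with constant $s$. Give $T(X\bx N)$ the quotient of the norm $\sum_is^{h_i}\|n_i\|$ on $S^d$. Then $\|v(0)\|\le s^\Delta+C_0s^{\Delta-1}\le(s+C_0)^\Delta$, which proves \eqref{step}.

Since $G$ contains the conformal vector, the weights of $T(X^{\bx n})$ are $O(n^2)$. By Nahm's inequality \cite[Theorem 3.5]{H3}, $\dim T(X^{\bx n})\le d^n$. There are $e^{O(\sqrt L)}$ ordered monomials that raise weights by at most $L$. So $X^{\bx n}$ has at most $d^n$ homogeneous generators, each in a weight space of dimension $e^{O(n)}$. An endomorphism is determined by their images.
\end{proof}

\section{Traces and formal duals}

We first let contragredients act on objects of $\cC$ by removing a tensor factor.

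\begin{prop}\label{ann}
For $B,Z\in\cC$, there is a unique intertwining operator $\A$ of type $\binom{Z}{B'\;B\bx Z}$, natural in $B$ and $Z$, such that
\begin{equation}\label{A1}
\A(y,z)\Y(b,u)=Y_Z(E(y,z-u)b,u).
\end{equation}
For $A\in\cC$, it has the following properties.
\begin{enumerate}
\item $\A(y,z)\Y(w,u)=\Y(\A(y,z-u)w,u)$ for $w\in B\bx A$.
\item For $a\in A$, a clockwise half turn takes $\Y(a,u)\A(y,z)$ to $\A(y,z)(\sigma_{A,B}\bx1)\Y(a,u)$. A counterclockwise half turn gives the same expression with $\sigma_{B,A}^{-1}$ in place of $\sigma_{A,B}$.
\item For $f:A\bx B\to D$ in $\cC$, there is an intertwining operator $\mathcal B$ of type $\binom{B'}{D'\,A}$ such that $\A(\eta,z)(f\bx1)\Y(a,u)=\A(\mathcal B(\eta,z-u)a,u)$.
\end{enumerate}
\end{prop}
\begin{proof}
Apply the right side of \eqref{A1} to $d\in Z$. After skew-symmetry and translation by $z$, it is a product of two intertwining operators that insert $d$ and $b$ and act on $y$. By Proposition \ref{twoleg}, it is a correlator and factors through $B\bx Z$ at $u=0$. This defines $\A$. Uniqueness and naturality follow from the surjectivity of $\Y$.

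For the same reason, $\Y(a,t)Y_Z(E(y,z-u)b,u)d$ is a correlator. Use the commutativity and associativity of $Y_Z$ with $\Y$, and then \eqref{A1}. This gives the three expansions
$$\Y(a,t)\A(y,z)\Y(b,u)d,\quad\A(y,z)\Y(b,u)\Y(a,t)d,\quad\Y(\A(y,z-t)\Y(b,u-t)a,t)d.$$
Comparing the last two at $u=t$ gives Part 1. The second is reached from the first by moving $t$ past $z$ and $u$ on the same side. Undoing the half turn around $u$ by commutativity in $\cC$ gives Part 2.

For Part 3, the symmetries of intertwining operators give $\mathcal B$ with
$$E(\eta,z)f\Y(a,u)b=E(\mathcal B(\eta,z-u)a,u)b.$$
Indeed, the vacuum components of the two sides are M\"obius transforms of the same three-point function, and the Jacobi identity determines the other components. Let both sides act on $d$ through $Y_Z$. The result is again a correlator by Proposition \ref{twoleg}. Apply \eqref{A1} on each side and let $b$ approach $d$.
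\end{proof}

Let $r\in\End(D)$ be nonzero. By \eqref{span} and \eqref{A1}, the coefficients of $\A(\eta,z)(r\bx1)w$ for $\eta\in D'$, $w\in D\bx Z$ span $Z$. For the same reason, if $\Y(r\psi,u)d=0$ for all $\psi\in D$, then $d=0$. In particular, $r$ can be cancelled: $r\bx g=0$ or $g\bx r=0$ implies $g=0$.

The following lemma is the form in which we use the idea of \cite{EP}.

\begin{lem}\label{relation}
Let $U\ne0$ be an object of an additive $\C$-linear braided category. Let $H_n\subset\End(U^{\bx n})$ be the span of the braids, and suppose that $\dim H_n\le C^n$. Then there are objects $D,D_0$ and morphisms $p:D\to U\bx D_0$, $q:U\bx D_0\to D$ and $0\ne r\in\End(D)$ such that
\begin{equation}\label{R}
1_U\bx r=(1_U\bx q)(\sigma_{U,U}\bx1)(1_U\bx p).
\end{equation}
\end{lem}
\begin{proof}
Choose $n\ge2$ with $\dim H_n<n\dim H_{n-1}$, and put $c_i=\sigma_{i-1}^{-1}\cdots\sigma_1^{-1}$. There is a nontrivial relation $\sum_{i=1}^nc_i(1\bx h_i)=0$ with $h_i\in H_{n-1}$. Let $j$ be maximal with $h_j\ne0$. For $i<j$, the braid relations give
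$$c_j^{-1}c_i=(\sigma_i^{-1}\cdots\sigma_2^{-1})\,\sigma_1\,(\sigma_2\cdots\sigma_{j-1}).$$
Multiply the relation by $c_j^{-1}$. Take $D=U^{\bx(n-1)}$ and $r=h_j$, and let $D_0$ be a direct sum of copies of $U^{\bx(n-2)}$.
\end{proof}

By Proposition \ref{growth}, this applies to every nonzero $U\in\cC$. With $f=q\sigma_{U,D_0}^{-1}$, the relation \eqref{R} is equivalent to
\begin{equation}\label{R2}
r\bx1_U=\sigma_{U,D}(1_U\bx f)(p\bx1_U).
\end{equation}

\begin{prop}\label{nondeg}
Let $U,Z\in\cC$. Then $U'$ is finitely generated. Moreover, if $w\in U\bx Z$ and $\A(y,z)w=0$ for all $y\in U'$, then $w=0$.
\end{prop}
\begin{proof}
Use \eqref{R2}, and let $\mathcal B$ correspond to $f$ as in Proposition \ref{ann}(3). Choose a cyclic submodule $N_1\subset D'$ that pairs nontrivially with $rD$. The coefficients of $\mathcal B(\eta,z)x$ for $\eta\in N_1$, $x\in D_0$ span a submodule $N\subset U'$. It is finitely generated by Lemma \ref{fg}.

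Suppose that $\A(y,z)w=0$ for all $y\in N$. Omitting variables, Parts 3 and 2 of Proposition \ref{ann} give in turn
$$\A(\eta)(f\bx1)\Y(x)w=0,\qquad\A(\eta)(\sigma_{U,D}\bx1)\Y(a)(f\bx1)\Y(x)w=0$$
for $\eta\in N_1$, $x\in D_0$ and $a\in U$. For $\psi\in D$, the coefficients of $\Y(p\psi)w$ are linear combinations of those of the series $\Y(a)\Y(x)w$. Hence \eqref{R2} gives $\A(\eta)\Y(r\psi)w=0$. By \eqref{A1} and \eqref{span}, $w=0$.

For $Z=V$ we have $\A=E$, so this shows $N^\perp=0$. Thus $U'=N$.
\end{proof}

It follows that a morphism $g:U\bx Z\to U\bx Z_1$ is determined by $F_g=\A(y,z)g\Y(a,u)$. Continue $F_g$ counterclockwise around $z=u$. By \eqref{A1}, $F_1$ becomes $F_{\theta^{-2}\bx1}$. By Proposition \ref{ann}(2), $F_{\sigma\bx1}$ becomes $F_{\sigma^{-1}\bx1}$. So \eqref{R} implies
\begin{equation}\label{R3}
\theta_U^{-2}\bx r=(1_U\bx q)(\sigma_{U,U}^{-1}\bx1)(1_U\bx p).
\end{equation}

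\begin{lem}\label{descent}
Let $0\ne r\in\End(D)$. Suppose that $\Lambda:D\bx A\to D\bx B$ and $\Psi:A\bx D\to B\bx D$ are morphisms in $\cC$ with $\Lambda\bx r=r\bx\Psi$. Then $\Psi=\tau\bx r$ and $\Lambda=r\bx\tau$ for a unique $\tau:A\to B$.
\end{lem}
\begin{proof}
The pairs $(a,b)$ with $\Psi\Y(a,u)=\Y(b,u)r$ form a submodule $\Gamma\subset A\oplus B$. By skew-symmetry and the remarks after Proposition \ref{ann}, $\Gamma\cap B=0$. For $w\in D\bx A$, apply Proposition \ref{ann}(1) to both sides of $\A(\eta)(\Lambda\bx r)\Y(w)=\A(\eta)(r\bx\Psi)\Y(w)$. We get
$$\Y(\A(\eta,z)\Lambda w,u)r=\Psi\Y(\A(\eta,z)(r\bx1)w,u).$$
So $\Gamma$ projects onto $A$, and is the graph of a morphism $\tau$ with $\Psi=\tau\bx r$. The remaining assertions follow by cancelling $r$.
\end{proof}

A {\it trace} on a braided category with a twist is a family of maps
$$\tr_U:\Hom(U\bx A,U\bx B)\to\Hom(A,B),$$
natural in $A$ and $B$, such that
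\begin{gather*}
\tr_U(g\bx1)=\tr_U(g)\bx1,\qquad\tr_U(\sigma_{U,U}^{\pm1})=\theta_U^{\pm1},\qquad\tr_V(g)=g,\\
\tr_{U\bx U_1}=\tr_{U_1}\tr_U,\qquad\tr_U(g(f\bx1))=\tr_{U_1}((f\bx1)g)\quad(f:U\to U_1).
\end{gather*}
Joyal, Street and Verity \cite{JSV} proved that a category with a trace embeds fully faithfully in a ribbon category, compatibly with the tensor product, braiding and twist. The objects of that category are the $A\bx B^*$.

\begin{thm}\label{ribbon}
The category $\cC$ has a trace, and hence embeds in this way in a $\C$-linear ribbon category $\cR$ with finite-dimensional morphism spaces. For $U$ and $r$ as in \eqref{R}, the morphism $1_{U^*}\bx r$ of $\cR$ factors through $D_0\in\cC$.
\end{thm}
\begin{proof}
For $g:U_1\bx A\to U\bx B$, put
$$k'=(\sigma_{A,U}\bx1)(1_A\bx p),\qquad k=(1_B\bx q)(\sigma_{B,U}^{-1}g\bx1).$$
Conjugating \eqref{R} by $\sigma_{B,D}$ and using the naturality of the braiding gives
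$$g\bx r=(1_U\bx k)(\sigma_{U_1,U}\bx1)(1_{U_1}\bx k').$$
Call a family $\tau:\Hom(U_1\bx A,U\bx B)\to\Hom(J\bx A,J\bx B)$, with $J$ fixed, {\it local} if it is natural in $A,B$ and satisfies $\tau(g\bx1)=\tau(g)\bx1$. For such a family,
\begin{equation}\label{unique}
\tau(g)\bx r=(1_J\bx k)(\tau(\sigma_{U_1,U})\bx1)(1_J\bx k').
\end{equation}
So a local family is determined by its value on $\sigma_{U_1,U}$.

Now take $U_1=U$ and put $\Lambda(g)=\sigma_{B,D}\,kk'\,\sigma_{A,D}^{-1}$. Equivalently,
$$\Lambda(g)=(q\bx1)(1\bx\sigma_{B,D_0})(g\bx1)(1\bx\sigma_{A,D_0}^{-1})(p\bx1).$$
This family is local with $J=D$, and $\Lambda(\sigma_{U,U})=r\bx1$ by \eqref{R}. Hence \eqref{unique} reads $\Lambda(g)\bx r=r\bx kk'$. By Lemma \ref{descent}, there is a local family $\tau_0$, with $J=V$, such that $kk'=\tau_0(g)\bx r$. By \eqref{R} and \eqref{R3}, $\tau_0(\sigma)=1$ and $\tau_0(\sigma^{-1})=\theta^{-2}$.

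Define $\tr_U(g)=\tau_0(g(\theta_U\bx1))$. This family is local and satisfies $\tr_U(\sigma^{\pm1})=\theta^{\pm1}$. Each of the three remaining axioms equates two local families, so it suffices to check it on the braiding. There these axioms read $\theta_V=1$, $\theta_{U\bx U_1}=\sigma^2(\theta\bx\theta)$ and $f\theta=\theta f$.

For the last assertion, take mates in $(1\bx r)\sigma_{U,D}^{-1}=(1\bx f)(p\bx1)$, which is \eqref{R2}. The left side becomes $1_{U^*}\bx r$ followed by a braiding. The right side becomes a composite $U^*\bx D\to D_0\to D\bx U^*$.
\end{proof}

\section{Convergence with contragredient insertions}

So far, $B^*$ is a formal object. We now use $\cR$ to predict the monodromy of correlation functions containing vectors of $B'$, and deduce their convergence.

Call an object $S$ of $\cR$ {\it elementary} if it is $A$ or $B^*$ with $A,B\in\cC$. In the second case we call it {\it dual}. Its vectors are those of $A$ or $B'$, respectively. For $g:S\bx Z\to Z_1$ with $Z,Z_1\in\cC$, define $\Y_g=g\Y$ if $S=A$. If $S=B^*$, define $\Y_g=\A\,g^\flat$, where $g^\flat:Z\to B\bx Z_1$ is the mate of $g$.

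Let $S_1,\dots,S_n$ be elementary. A morphism $e:S_1\bx\cdots\bx S_n\bx Z_n\to Z_0$ {\it splits} if it is the composite of a chain $g_i:S_i\bx Z_i\to Z_{i-1}$ with all $Z_i\in\cC$. We then form the series
$$F_e=\langle d',\Y_{g_1}(s_1,z_1)\cdots\Y_{g_n}(s_n,z_n)d\rangle.$$
A braid $\gamma$ of $n$ points in $\C^\times$ acts by $e\mapsto e\gamma$, with the strand at $0$ labelled by $Z_n$.

\begin{lem}\label{chains}
\begin{enumerate}
\item $F_e$ depends only on $e$, and linearly.
\item Let $\gamma$ be a half turn of two adjacent points whose objects are not both dual. If $e$ and $e\gamma$ split, then coefficientwise continuation along $\gamma$ takes $F_e$ to $F_{e\gamma}$.
\item The same holds when $\gamma$ rotates $z_i,\dots,z_n$ once around $0$.
\end{enumerate}
\end{lem}
\begin{proof}
Commutativity in $\cC$ and Proposition \ref{ann}(2) allow a nondual object to move one step to the right, by either half turn $\gamma$. This turns a chain with composite $e$ into a chain with composite $e\gamma$. For a move past $B^*$, this uses
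$$(1_A\bx\ev)(\sigma_{B^*,A}\bx1_B)=(\ev\bx1_A)(1_{B^*}\bx\sigma_{B,A}^{-1})$$
and its mirror image. Move all nondual objects to the right. By naturality, the resulting series is $\A\cdots\A\,g\,\Y\cdots\Y$, where $g$ is the mate of the composite. Since $\cC\to\cR$ is faithful and continuation is injective, Part 1 follows.

In Part 2, one of $\gamma$ and $\gamma^{-1}$ is a move of the kind just considered. Part 3 follows from $\Y_g(s,e^{2\pi i}z)=\theta\Y_g(\theta^{-1}s,z)\theta^{-1}$ and the ribbon identities.
\end{proof}

The lemma says nothing about exchanging two dual objects. The next theorem supplies this, together with convergence.

\begin{thm}\label{conv}
Given $B_1,\dots,B_k\in\cC$, there are $K\in\cC$ and $0\ne\rho\in\End(K)$ with the following property. Let $S_1,\dots,S_n$ be elementary objects whose dual members are $B_1^*,\dots,B_k^*$ in any order. Let $Z,Z_0\in\cC$ and
$$e:S_1\bx\cdots\bx S_n\bx(Z\bx K)\to Z_0.$$
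Then $e\rho:=e(1\bx\rho)$ splits. The series $F_{e\rho}$ is the expansion of a Nilsson class function, and its continuation along any braid $\gamma$ is $F_{e\gamma\rho}$.
\end{thm}
\begin{proof}
We use induction on $k$, and may assume that all $B_j$ are nonzero. For $k=0$, take $K=V$, $\rho=1$ and apply Theorem \ref{huang} and Proposition \ref{twoleg}. Suppose that $(K_1,\rho_1)$ works for $B_1,\dots,B_{k-1}$.

{\it The auxiliary field.} Let $(D,r)$ be the tensor product of the pairs that Lemma \ref{relation} gives for $B_1,\dots,B_k$. Then $r\ne0$, and for each $j$ Theorem \ref{ribbon} gives
\begin{equation}\label{absorb}
1_{B_j^*}\bx r=\beta_j\alpha_j,\qquad\alpha_j:B_j^*\bx D\to P_j,\quad P_j\in\cC.
\end{equation}
Put $(K_2,\rho_2)=(D\bx K_1,r\bx\rho_1)$. Any morphism precomposed with $\rho_2$ splits, provided that its dual objects are among $B_1^*,\dots,B_k^*$. To see this, build the chain from the right. At a nondual object, take the tensor product. At $B_j^*$, use the factorization supplied by the $j$-th tensor factor of $r$, which leaves the other factors available.

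Add to the list the object $D$, with a vector $r\psi$ at a new point $u$, and use $Z\bx K_2$ at the origin. For each ordering of the $n+1$ points, let $\mathcal E$ be the space of morphisms from the corresponding tensor product to $Z_0$. For $e\in\mathcal E$, write $F(e)=F_{e\rho_2}$, with all vectors fixed. Since $\rho_2$ commutes with braids, Lemma \ref{chains} applies to these series for every half turn involving $u$.

{\it Removing the monodromy.} The spaces $\mathcal E$ form a local system of finite rank on the configuration space of $n+1$ points in $\C^\times$. By \cite{D}, it comes from an algebraic vector bundle with a regular connection. The configuration space is affine. Hence there are finitely many algebraic sections $\Phi_\nu$ of this bundle and $\Phi^\nu$ of its dual such that
\begin{equation}\label{unity}
\sum_\nu\Phi_\nu\otimes\Phi^\nu=\mathrm{id}.
\end{equation}
Let $\Phi$ be one of the $\Phi_\nu$. In each ordering, write $\Phi=\sum_m\varphi_me_m$, with $e_m$ a basis of $\mathcal E$ and $\varphi_m$ of Nilsson class. Expand the $\varphi_m$ and put
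$$P=\sum_m\varphi_mF(e_m).$$
The products are defined because the exponents of the ratios of successive variables are bounded below. The section $\Phi$ is single valued. So by Lemma \ref{chains}(3), $P$ has integral exponents and no logarithms.

Consider two orderings that differ by exchanging $u$ with an adjacent $z_i$. Put $u=tz_i$ and take a coefficient in the $z$'s. By Lemma \ref{chains}(2), the two resulting series are the expansions of one single-valued Nilsson class function of $t$. This function is therefore rational, with poles only at $0,1,\infty$.

Its pole order at $t=1$ is bounded independently of the coefficient. If $S_i$ is nondual, this follows from associativity in $\cC$, the lower truncation of $\Y(s_i,z_i-u)r\psi$, and the moderate growth of the $\varphi_m$. If $S_i=B_j^*$, place $u$ immediately to the right of $z_i$. Then \eqref{absorb}, Lemma \ref{chains}(1)and Proposition \ref{ann}(1) give the expansion
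\begin{equation}\label{fuse}
F(e)(\dots,y,r\psi,\dots)=F_{e\beta_j\rho_2}(\dots,\Y_{\alpha_j}(y,z_i-u)\psi,\dots),
\end{equation}
where the fused vector is inserted at $u$. The bound now follows from the lower truncation of $\Y_{\alpha_j}(y,z_i-u)\psi$.

Consequently, for large $N$ and a fixed ordering of $z_1,\dots,z_n$, the formal series
$$Q=P\prod_{i=1}^n(u-z_i)^N$$
does not depend on the place of $u$ in the ordering. Placing $u$ last bounds its exponents from below, and placing it first bounds them from above. Thus
\begin{equation}\label{poly}
Q=\sum_{|l|\le L}Q_l(z_1,\dots,z_n)u^l,
\end{equation}
where the $Q_l$ are iterated Laurent series.

{\it Applying the induction hypothesis.} Let $z_i$ be the position of $B_k^*$, and expand \eqref{poly} at $u=z_i$. In \eqref{fuse}, move the fused vector from $u$ to $z_i$ by the $L(-1)$-derivative property. Each Taylor coefficient of $Q$ is then a finite sum of series $F_{e_m\beta_k\rho_2}$, multiplied by polynomials and by coefficients of the $\varphi_m$ along $u=z_i$.

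These series contain $P_k\in\cC$ in place of $B_k^*$, and $\rho_1$ is a tensor factor of $\rho_2$. By induction, they are of Nilsson class and have the predicted continuation along all braids. A braid of the $n$ points lifts to a braid in which $u$ travels beside $z_i$, and $e\mapsto e\beta_k$ intertwines the two actions by naturality. Since $\Phi$ is single valued, each Taylor coefficient of $Q$ is the expansion of a single-valued Nilsson class function. This function is the same for all orderings of the $z$'s, and it lies in $\C[z_a^{\pm1},(z_a-z_b)^{-1}]$.

The first $2L+1$ Taylor coefficients determine the $Q_l$ by a linear system that is invertible over $\C[z_i^{\pm1}]$. So in every ordering, $P$ is the expansion of one rational function $P_\nu$, which is regular on the configuration space. By \eqref{unity},
$$F(e)=\sum_\nu\Phi^\nu(e)P_\nu.$$
This is of Nilsson class and has the predicted continuation.

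Finally, take coefficients at $u=0$. The coefficients of $\Y(\psi,u)d$ span $D\bx Z\bx K_2\cong Z\bx D\bx K_2$. Hence $K=D\bx K_2$ and $\rho=r\bx\rho_2$ have the required property.
\end{proof}

We can now remove the auxiliary object $K$. For modules $W_1,\dots,W_n$ and vectors $y_i\in W_i'$, $w_i\in W_i$, define the {\it Wick function}
$$\Omega=Y(E(y_1,z_1-u_1)w_1,u_1)\cdots Y(E(y_n,z_n-u_n)w_n,u_n)\mathbf 1.$$
Its matrix coefficients are formal series in the $z_i-u_i$, with coefficients rational in the $u_i$.

\begin{thm}\label{wick}
For $B_1,\dots,B_n\in\cC$, the Wick function is a correlator. Its branches, regarded as multilinear functions of the vectors, span a space of dimension at most $\dim\End(B_1\bx\cdots\bx B_n)$.
\end{thm}
\begin{proof}
Apply Theorem \ref{conv} to $B_1^*,B_1,\dots,B_n^*,B_n$, with $Z=V$ and $e=\ev\bx\cdots\bx\ev\bx1_K$. By \eqref{A1}, the series
$$\Bigl\langle d',\prod_iY_K(E(y_i,z_i-u_i)w_i,u_i)\,\rho d\Bigr\rangle$$
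is an expansion of a Nilsson class function. Let all $2n$ points approach one nonzero point. By associativity for the module $K$, the term of intermediate weight $0$ is $\langle d',\rho d\rangle$ times the vacuum component of $\Omega$. Choose $\langle d',\rho d\rangle=1$. Then the vacuum component of $\Omega$ is of Nilsson class. The Jacobi identity expresses every other component as a finite sum of vacuum components with polynomial coefficients.

Braids inside the cluster preserve the space of morphisms $e_0\bx1_K$, where
$$e_0\in\Hom_{\cR}(B_1^*\bx B_1\bx\cdots\bx B_n^*\bx B_n,V)\cong\End(B_1\bx\cdots\bx B_n).$$
This gives the bound.
\end{proof}

\section{Proof of the main theorem}

In this section we recover the tensor product from the Wick functions, and then construct evaluation and coevaluation maps.

The operators $Y(E(y_i,z_i-u_i)w_i,u_i)$ commute with each other. Hence a point can be moved around a complete pair $(z_i,u_i)$ without changing the branch of $\Omega$. Replacing $W_i$ by $W_i'$ gives a branch of the same function, up to a twist on either member of the pair. Replacing $W_i$ by a subquotient gives a restriction of $\Omega$. So both operations preserve the property of being a correlator.

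The {\it nested branch} is the branch on $z_n>\dots>z_1>u_1>\dots>u_n$ obtained by opening each pair around the preceding ones. Suppose that the Wick function of $W_1,W_2$ is a correlator. Suppose also that Lemma \ref{ope} applies to its nested branch at $u_1=u_2$, and that the resulting $M$ is a module. We then say that the product is {\it defined}, and write $W_1\wk W_2=M$ and $\Y=\Y_\Omega$.

By M\"obius covariance, the intermediate weights at $z_1=z_2$ are the same as at $u_1=u_2$. A second application of Lemma \ref{ope} leaves a two-point function, that is, an invariant pairing. This pairing is nondegenerate on both sides. We obtain a surjective intertwining operator $\Y'$ of type $\binom{(W_1\wk W_2)'}{W_2'\;W_1'}$ such that
\begin{equation}\label{factor}
\Omega=E\bigl(\Y'(y_2,z_2-z_1)y_1,\,z_1-u_2\bigr)\,\Y(w_1,u_1-u_2)w_2,
\end{equation}
up to the overall translation $e^{u_2L(-1)}$. In particular, $(W_1\wk W_2)'\cong W_2'\wk W_1'$.

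By \eqref{factor}, a Wick function containing $W_1\wk W_2$ is obtained by taking coefficients from the one containing $W_1$ and $W_2$ separately. So the former is a correlator whenever the latter is.

The naturality of $E$ shows that $\wk$ is an additive bifunctor wherever it is defined. It preserves surjections, and hence by duality injections. If $W_1\wk W_2$ is defined, then so is the product of any subquotients of $W_1$ and $W_2$, and that product is a subquotient of $W_1\wk W_2$.

\begin{lem}\label{basic}
For $A,B\in\cC$, the products $A\wk B$, $B'\wk A'$ and $A\wk B'$ are defined. The first is $A\bx B$, with its canonical intertwining operator, and the second is $(A\bx B)'$.
\end{lem}
\begin{proof}
Move the point carrying $A'$ to $\infty$. By Proposition \ref{twoleg}(2), $A\wk B$ is defined and is a quotient of $A\bx B$. By \eqref{A1}, the kernel consists of the vectors $w$ with $E(y_2)\A(y_1)w=0$ for all $y_1\in A'$ and $y_2\in B'$. It is zero by Proposition \ref{nondeg}. The assertion about $B'\wk A'$ follows by duality.

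By Proposition \ref{nondeg}, $A'$ and $B'$ are finitely generated. So Proposition \ref{twoleg}(3) and Lemma \ref{fg} show that $A\wk B'$ is defined.
\end{proof}

\begin{lem}\label{assoc}
Suppose that the Wick function of $W_1,\dots,W_n$ is a correlator, and that their product is defined for one ordering and bracketing. Then it is defined for every ordering and bracketing whose proper subproducts are defined. A path between the corresponding corners induces an isomorphism of the two products. This isomorphism takes the continuation of the first composite of operators $\Y$ to the second.
\end{lem}
\begin{proof}
Expand the nested branch along the divisor where $u_1,\dots,u_n$ collide, and let $\Omega_h$ be the term of intermediate weight $h$. Regard $\Omega_h$ as a function of the $w_i$ and the $u_i-u_n$, with values in the space of functions of the remaining data. Let $M_h$ be the span of its values.

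By repeated use of \eqref{factor}, the coefficients of $\Omega_h$ at the first corner span a copy of the weight $h$ subspace of the first product. This space is finite dimensional, so by analytic continuation it equals $M_h$. Hence $M_h$ is also the span of the coefficients at any other corner. If the path braids the $u_i$, move the $z_i$ along the mirror image path. This restores the nested branch, since complete pairs commute.

Thus at the second corner the intermediate weights lie in finitely many sets $h+\N$, and the coefficient spaces are finite dimensional. So the second product is defined, and both products are identified with $\bigoplus_hM_h$. The action of $V$ is given in both cases by an insertion on a contour around the whole cluster.
\end{proof}

Let $\cO$ be the full subcategory of modules isomorphic to subquotients of the modules $A\wk B'$ with $A,B\in\cC$.

\begin{prop}\label{braided}
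The category $\cO$ contains $\cC$ and is closed under finite direct sums, subquotients, contragredients and $\wk$. Conclusions 2 and 4 of Theorem \ref{main} hold.
\end{prop}
\begin{proof}
From the definition, $V\wk W\cong W\cong W\wk V$, so $\cC\subset\cO$. Closure under sums and contragredients follows from additivity and duality. By Theorem \ref{wick} and \eqref{factor}, all Wick functions of objects of $\cO$ are correlators. Lemmas \ref{basic} and \ref{assoc} give
$$(A_1\wk B_1')\wk(A_2\wk B_2')\cong(A_1\bx A_2)\wk(B_2\bx B_1)'.$$
Passing to subquotients, we see that $\wk$ is defined on all of $\cO$ and takes values in $\cO$.

The matrix coefficients of a composite of operators $\Y$ are coefficients of a Wick function, and so are of Nilsson class. Define the associator and the braiding by Lemma \ref{assoc}, using the real path and the counterclockwise half turn. They are natural, because the coefficients of the composites span the products. For the same reason, homotopic paths give equal isomorphisms, which proves the pentagon and hexagon identities. The triangle identity follows by inserting $\mathbf 1$. The identity $\Y(w,e^{2\pi i}z)=\theta\Y(\theta^{-1}w,z)\theta^{-1}$ shows that $\theta$ is a twist. The structure morphisms of $\cC$ are characterized by the same continuations, so the two structures agree on $\cC$ by Lemma \ref{basic}.
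\end{proof}

Since $\wk$ was not defined by a universal property, the existence of evaluation maps needs a proof.

\begin{prop}\label{eval}
For $W\in\cO$, there is a morphism $\ev_W:W'\wk W\to V$ with $\ev_W\Y=E$.
\end{prop}
\begin{proof}
Let $W\ne0$ be a subquotient of $A\wk B'$. By Lemma \ref{assoc}, a linear combination of braids vanishes on $W^{\wk n}$ if the corresponding combination of branches of the Wick function of $W,\dots,W$ vanishes. That function is obtained from the Wick function of $A,B,\dots,A,B$ by taking coefficients and restricting. Hence Theorem \ref{wick} and Proposition \ref{growth} give
$$\dim H_n\le\dim\End((A\bx B)^{\bx n})\le C^n.$$
So Lemma \ref{relation} provides a relation \eqref{R} in $\cO$, with $U=W$.

Omitting variables, apply both sides of \eqref{R} to $\Y(w)\psi$, and pair with $\Y'(\eta)y$ using $E$. By \eqref{factor}, the left side becomes the Wick function of the pairs $(y,w)$ and $(\eta,r\psi)$. The right side becomes a sum of coefficients of functions
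$$E\bigl(\Y'(x')\Y'(y_2)y\bigr)(\sigma\wk1)\Y(w)\Y(w_2)x,\qquad x\in D_0,\ x'\in D_0'.$$
The choice of these coefficients depends only on $p\psi$ and $q'\eta$.

Each such function is obtained by inserting $E(x')x$ into a four-point function in which $y$ is paired with $w_2$, and $y_2$ with $w$. A half turn of $y$ and $w$ turns this four-point function into the branch with adjacent pairs $(y_2,w)$, $(y,w_2)$. Moving $y_2$ to the far right then gives the nested branch, up to a twist on $y_2$. So the expansion of the right side as $y$ approaches $w$ factors through $W\wk W'\cong W'\wk W$.

Now suppose that a finite linear combination of coefficients of series $\Y(y,z)w$ vanishes in $W'\wk W$. Let $v\in V$ be the same combination of coefficients of the series $E(y,z)w$. The combination vanishes on the right side of the relation, and therefore on the left. This means that $Y(v,u)E(\eta,z)r\psi=0$ for all $\eta$ and $\psi$. By \eqref{span}, $Y(v,u)\mathbf 1=0$, so $v=0$. Thus $\ev_W$ is well defined. It is a module map because $\Y$ and $E$ are intertwining operators.
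\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{braided}, it remains to prove Conclusion 3 and finite length. Let $W\in\cO$ and $M=W\wk W'$. The operator $\Y'$ identifies $M'$ with $W\wk W'$, so Proposition \ref{eval} gives $\ev_{W'}:M'\to V$. Let $c:V\to M$ be its transpose.

Consider the Wick function of $W$ and $W'$. By \eqref{factor}, one of its expansions is $E(\Y'(w_2)y_2)\Y(w)y$. Move $w_2$ to the far right and use associativity in $\cO$. We obtain the expansion
$$E(y_2)(1\wk\ev_W)\Y(\Y(w)y)w_2,$$
up to a power of the twist on $w_2$. The coefficients of $\Y(w)y$ span $M$. So for every $m\in M$, the same continuation takes $E(\Y'(w_2)y_2)m$ to $E(y_2)(1\wk\ev_W)\Y(m)w_2$, up to that twist.

For $m=c(\mathbf 1)$, the first function is $E_{W'}(w_2)y_2$. Its continuation is $E_W(y_2)w_2$, again up to a twist. Since $E_W$ is nondegenerate, $(1\wk\ev_W)(c\wk1)$ is an automorphism of $W$. Compose $c$ with the inverse automorphism on the first factor. This gives $\coev_W:V\to W\wk W'$ with
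\begin{equation}\label{zigzag}
(1\wk\ev_W)(\coev_W\wk1)=1_W.
\end{equation}
The other composite $f=(\ev_W\wk1)(1\wk\coev_W)$ satisfies $\ev_W(f\wk1)=\ev_W$ by \eqref{zigzag}. Hence $f=1_{W'}$ by nondegeneracy. Thus $W'$ is a dual of $W$. The dual of a morphism is its transpose, by the naturality of $E$. Since $\theta_{W'}$ is the transpose of $\theta_W$, the twist is ribbon.

Finally, $\coev_W(\mathbf 1)$ is a finite sum of coefficients of series $\Y(w_i,z)y_i$. So $\coev_W$ factors through $W_0\wk W'$, where $W_0$ is the submodule generated by the $w_i$. By \eqref{zigzag}, $W_0=W$. Hence every object of $\cO$ is finitely generated. As $\cO$ is closed under submodules, its objects are Noetherian. As it is closed under contragredients, they are also Artinian, and so they have finite length.
\end{proof}

\begin{thebibliography}{CJORY}
\small
\bibitem[CJORY]{CJORY} T. Creutzig, C. Jiang, F. Orosz Hunziker, D. Ridout and J. Yang, Tensor categories arising from the Virasoro algebra, {\it Adv. Math.} {\bf 380} (2021), 107601.
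\bibitem[CY]{CY} T. Creutzig and J. Yang, Tensor categories of affine Lie algebras beyond admissible levels, {\it Math. Ann.} {\bf 380} (2021), 1991--2040.
\bibitem[D]{D} P. Deligne, {\it \'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. {\bf 163}, Springer, 1970.
\bibitem[DHR]{DHR} S. Doplicher, R. Haag and J. E. Roberts, Local observables and particle statistics II, {\it Comm. Math. Phys.} {\bf 35} (1974), 49--85.
\bibitem[EP]{EP} P. Etingof and D. Penneys, Rigidity of non-negligible objects of moderate growth in semisimple braided categories, arXiv:2412.17681.
\bibitem[FHL]{FHL} I. Frenkel, Y.-Z. Huang and J. Lepowsky, On axiomatic approaches to vertex operator algebras and modules, {\it Mem. Amer. Math. Soc.} {\bf 104} (1993).
\bibitem[FZ]{FZ} I. Frenkel and Y. Zhu, Vertex operator algebras associated to representations of affine and Virasoro algebras, {\it Duke Math. J.} {\bf 66} (1992), 123--168.
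\bibitem[H0]{H0} Y.-Z. Huang, Generalized rationality and a ``Jacobi identity'' for intertwining operator algebras, {\it Selecta Math.} {\bf 6} (2000), 225--267.
\bibitem[H1]{H1} Y.-Z. Huang, Differential equations and intertwining operators, {\it Commun. Contemp. Math.} {\bf 7} (2005), 375--400.
\bibitem[H2]{H2} Y.-Z. Huang, Rigidity and modularity of vertex tensor categories, {\it Commun. Contemp. Math.} {\bf 10} (2008), 871--911.
\bibitem[H3]{H3} Y.-Z. Huang, $C_1$-cofiniteness and vertex tensor categories, arXiv:2509.20737.
\bibitem[HLZ]{HLZ} Y.-Z. Huang, J. Lepowsky and L. Zhang, Logarithmic tensor category theory, I--VIII, arXiv:1012.4193, 1012.4196, 1012.4197, 1012.4198, 1012.4199, 1012.4202, 1110.1929, 1110.1931.
\bibitem[JSV]{JSV} A. Joyal, R. Street and D. Verity, Traced monoidal categories, {\it Math. Proc. Cambridge Philos. Soc.} {\bf 119} (1996), 447--468.
\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, Tensor structures arising from affine Lie algebras, I--IV, {\it J. Amer. Math. Soc.} {\bf 6} (1993) and {\bf 7} (1994).
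\bibitem[Mc]{Mc} R. McRae, Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras, arXiv:2611.17732.
\bibitem[MN]{MN} R. McRae and C. Negron, Cocompletions for non-abelian vertex tensor categories, arXiv:2606.07987.
\bibitem[Mi]{Mi} M. Miyamoto, $C_1$-cofiniteness and fusion products for vertex operator algebras, in {\it Conformal Field Theories and Tensor Categories}, Springer, 2014, 271--279.
\bibitem[N]{N} W. Nahm, Quasi-rational fusion products, {\it Int. J. Mod. Phys. B} {\bf 8} (1994), 3693--3702.
\bibitem[W]{W} A. Wassermann, Operator algebras and conformal field theory III, {\it Invent. Math.} {\bf 133} (1998), 467--538.
\end{thebibliography}

\end{document}
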